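# Nonlinear stability of Dressler's roll waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Froude number $F>2$, every uniform flow of the inviscid Saint-Venant equations is unstable. We prove that trains of Dressler's discontinuous roll waves can nevertheless be nonlinearly stable. First, for all $F>2$ and all amplitudes, spectral stability implies global nonlinear stability on the line and convergence to a nearby, possibly aperiodic, train. Second, for every $2<F\le3$, we prove without computer assistance that an interval of periods is spectrally stable, and we identify its lower endpoint exactly.

## 1. Introduction

Shallow water on an incline is modelled by
$$h_t+(hu)_x=0,\qquad (hu)_t+\Big(hu^2+\frac{h^2}{2F^2}\Big)_x=h-|u|u ,$$
with or without added viscosity. For $F>2$, constant states, and hence solitary waves, have unstable essential spectrum. Yet persistent trains of roll waves are observed. Dressler [D] constructed such trains in 1949.

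In the viscous case, Yang and Zumbrun [YZ] showed that very long periodic waves inherit the instability of the solitary wave. They asked for a rigorous version of the heuristic of [BJRZ] (see also [PSU]) that a train is stable when each wave de-amplifies the signal passed to it by its neighbour. We make this mechanism into a nonlinear stability proof for the inviscid equations.

**Best previous results.**

- For viscous roll waves, spectral stability implies nonlinear stability [JZN]. Stable waves are known rigorously in the small-amplitude limit $F\to2$, by a computer-assisted proof [B, BJNRZ].
- For Dressler's waves, Noble [N] proved high-frequency spectral stability for long periods.
- Johnson, Noble, Rodrigues, Yang and Zumbrun [JNRYZ] developed the spectral theory, found an explicit low-frequency boundary, and computed the stability diagram numerically. They showed that $\lambda=0$ is an eigenvalue for *every* Floquet exponent, so the usual diffusive theory does not apply.
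- Rodrigues and Zumbrun [RZ] proved linear damping estimates, assuming high-frequency spectral stability.

To my knowledge, no global nonlinear stability theorem was known for Dressler's waves, even conditionally, and none of these waves had been proved spectrally stable.

### 1.1 Roll-wave trains

We use the Lagrangian mass coordinate and $\tau=1/h$, multiply $u$ by $F$, and divide $t$ by $F$. For $u>0$ the system becomes
$$\tau_t-u_x=0,\qquad u_t+\Big(\frac1{2\tau^2}\Big)_x=G:=F^2-\tau u^2. \tag{1}$$
The sound speed is $a=\tau^{-3/2}$. By the symmetry $(\tau,u,x,t)\mapsto(k^{-2}\tau,ku,k^4x,kt)$ we may take the wave speed to be $1$. Put
$$d=\frac{F-2}3,\quad \tau_*=1+d,\quad Q=(F-\tau)^2-\tau,\quad g=-(\tau-1)Q,\quad m=\frac{\tau^2+\tau+1}{\tau^3Q},$$
and let $\tau_h\in(1,F)$ be the smaller root of $Q$. With $z=x-t$, Dressler's smooth profile is given by
$$\bar u=F+1-\bar\tau,\qquad \bar\tau_z=-1/m(\bar\tau),\qquad\bar\tau(0)=1 .$$
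It satisfies $(1-a^2)\bar\tau_z=g(\bar\tau)=G(\bar\tau,\bar u)$, and it is sonic at $z=0$.

For each $\tau_+\in(1,\tau_h)$ there is a unique $\tau_-\in(0,1)$ with
$$\tau_++\tau_-=2\tau_+^2\tau_-^2. \tag{2}$$
The profile states $\tau_-$ on the left and $\tau_+$ on the right form a Lax shock of speed $1$. We write $[f]=f_+-f_-$.

Any sequence $(\tau_j)_{j\in\mathbb Z}$ in a compact subset of $(1,\tau_h)$ defines a travelling wave, which we call a **train**. Its $j$-th shock has $\tau_+=\tau_j$, and consecutive shocks are joined by pieces of the smooth profile. Constant sequences give Dressler's periodic waves. Their period increases with $\tau_+$, and $\tau_+\to\tau_h$ is the solitary-wave limit.

### 1.2 Spectral stability

Write a normal mode as $(\delta\tau,\delta u)=e^{\lambda t}(w_z,\lambda w-w_z)$, and regard $w$ as a function of $\tau=\bar\tau(z)$. With $'=d/d\tau$ and $u=F+1-\tau$, the linearization of (1) is
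$$g\,w''=\lambda\big(2w'+m(\lambda+2\tau u)w\big). \tag{3}$$
Let $w(\tau,\lambda)$ be the solution analytic at $\tau=1$ with
$$w(1)=1,\qquad w'(1)=-1/d-\lambda m(1)/2 .$$
By the Frobenius method it is analytic in $\lambda$ for $\operatorname{Re}\lambda>-F(F-2)/2$. For $\operatorname{Re}\lambda\ge0$, $\lambda\neq0$, only its multiples give $H^1$ modes.

Let $\ell$ be the affine function with $\ell(\tau_\pm)=g(\tau_\pm)$, and let $\kappa<0$ be its slope. Define
$$\Phi_\pm(\lambda)=\big((2\lambda+\kappa)w-gw'\big)\big|_{\tau_\pm},\qquad T=\Phi_+/\Phi_- .$$
For a shock displacement $\chi e^{\lambda t}$, the linearized jump conditions are
$$\lambda(\chi[\tau]+[w])=0,\qquad 2\lambda\chi[\tau]+[g(w'+\chi)]=0.$$
Hence the nonzero eigenvalues of the periodic wave with $\operatorname{Re}\lambda\geq0$ and Floquet multiplier $\gamma$ are the roots of $\Phi_-=\gamma\Phi_+$. This is the Evans–Lopatinsky condition of [JNRYZ] with its universal factor $\lambda$ removed.

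We call $\tau_+$ **spectrally stable** if:

- **(S1)** $\Phi_-(\lambda)\ne\gamma\Phi_+(\lambda)$ whenever $\operatorname{Re}\lambda\ge0$, $|\gamma|=1$ and $(\lambda,\gamma)\ne(0,1)$;
- **(S2)** $1-|T(i\omega)|^2\ge c\,\omega^2$ for small real $\omega$ and some $c>0$.

Condition (S2) is the usual quadratic tangency of the spectral curve through the origin. Let $\mathcal S_F$ denote the set of spectrally stable $\tau_+$.

### 1.3 Results

Let $U=(\tau,u)$ be piecewise $H^2$ with jumps at $\xi_j$. Let $U_j$ be its restriction to the *cell* $(\xi_j,\xi_{j+1})$, pulled back affinely to $(0,1)$. Put
$$\operatorname{dist}_j(U,\tilde U)=\|U_j-\tilde U_j\|_{H^2(0,1)}+\big|(\xi_{j+1}-\xi_j)-(\tilde\xi_{j+1}-\tilde\xi_j)\big|,\qquad \operatorname{dist}^2=\sum_j\operatorname{dist}_j^2 .$$
Data are *compatible* if, at each shock, the Hugoniot relation $[u]^2+[\tau][1/(2\tau^2)]=0$ and its first time derivative, computed from (1), hold initially. For example, perturbations of a train that vanish near its shocks are compatible.

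**Theorem 1.** *Let $F>2$ and let $K\subset\mathcal S_F$ be compact. There are $\varepsilon_0,C>0$ with the following property. Let $\bar U$ be any train, periodic or not, with all $\tau_j\in K$. Let $U_0$ be compatible data with $\varepsilon:=\operatorname{dist}(U_0,\bar U)\le\varepsilon_0$.*

*Then (1) has a unique global piecewise $H^2$ solution with data $U_0$. Its discontinuities are Lax shocks, none is created or lost, and*
$$\sup_{t\ge0}\operatorname{dist}(U(t),\bar U)\le C\varepsilon .$$
*Moreover, there is a train $U^\infty$ with $\|(\tau_j^\infty-\tau_j)_j\|_{\ell^2}\le C\varepsilon$ such that*
$$\sup_j\Big(\operatorname{dist}_j(U(t),U^\infty)+|\dot\xi_j(t)-1|\Big)\to0\qquad(t\to\infty).$$

One cannot require $U^\infty=\bar U$, because nearby trains are exact solutions. No integrability or zero-mass condition is imposed on the perturbation.

**Theorem 2.** *Let $2<F\le3$. The algebraic equation $\ell(\tau_*)=0$ has exactly one solution $\tau_+=\tau_c(F)$ in $(1,\tau_h)$. Periodic waves with $\tau_+<\tau_c$ have a positive eigenvalue. There is $\tau_c'>\tau_c$ with $(\tau_c,\tau_c')\subset\mathcal S_F$.*

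Thus **nonlinearly stable roll waves exist for every $F\in(2,3]$**. They need not be small: at $F=3$ the depth more than doubles across each shock. The instability statement is essentially the subharmonic index of [JNRYZ]; the stability statement is new.

We do not treat the viscous equations, locate the upper end of the stable band, or verify (S1)–(S2) for general $F>3$.

**Method.** Information crosses sonic points in only one direction. To first order, cell $j$ therefore passes a scalar signal $\sigma_j$ to cell $j-1$ through the transfer function $T$. Spectral stability says that $T$ is a contraction, which is the precise form of de-amplification. The resulting $L^2$-in-time inequalities telescope in $j$, as in the string stability of car-following models [CHM]. Two exact conservation laws control the nonlinear terms and the infinitely many neutral modes.

**Local theory.** We use the standard local theory of one-dimensional Lax shocks ([LY]; see [IL] for the $H^2$ form), in the following version.

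> There is $t_0>0$ such that, for each small $\delta>0$, compatible data with $\sup_j\operatorname{dist}_j(U_0,\bar U)$ sufficiently small have a unique solution on $[0,t_0]$, and $\sup_j\operatorname{dist}_j(U(t),\bar U)\le\delta$. It is cellwise in $C^0H^2\cap C^1H^1$, and its second derivatives have $L^2$ traces on the shocks.

The zeroth-order source does not affect this theory. Finite propagation speed reduces it to a single shock, and compactness of $K$ makes it uniform in $j$. The Lopatinsky condition is visible in (10) below.

## 2. The transfer function

Define $\theta$ by $\theta(1)=0$ and $\theta'=(1-a)/g=-m/(1+a)$. Then $\theta_+<0<\theta_-$. Since $g\theta'^2-2\theta'=m$, the substitution $w=e^{\lambda\theta}\hat w$ removes the $\lambda^2$ term from (3):
$$g\hat w''=2a\lambda(\hat w'+p\hat w),\qquad p=I-\frac3{4\tau},\qquad I=\frac{(s^2+s+1)\,u\,(u+2/s)}{2(s+1)\,Q},\qquad s=\sqrt\tau .$$
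Note that $p(1)=1/d$. Put
$$E=e^{-\int_1^\tau p},\qquad h=p^2-p',\qquad\psi=\hat w'+p\hat w,\qquad W=\hat w/E,\qquad\Psi=E\psi .$$
(From now on $h$ denotes this function.) Then
$$W'=\Psi/E^2,\qquad\Psi'=\frac{2a\lambda}g\Psi-E^2hW,\qquad W(1)=1,\quad\Psi(1)=0. \tag{4}$$
Integrating $(\kappa\hat w-\ell\hat w')'=-\ell\hat w''$ gives
$$\Phi_\pm=e^{\lambda\theta_\pm}(\Phi_0+\lambda Z_\pm),\qquad \Phi_0=\frac{\ell(\tau_*)}d,\qquad Z_\pm=(1+a_\pm)\hat w(\tau_\pm)-\int_1^{\tau_\pm}\frac{2a\ell}g\,\psi\,d\tau. \tag{5}$$

**Lemma 3.** *For $\operatorname{Re}\lambda\ge0$, locally uniformly in $\tau$ and $\tau_+$, the functions $\hat w,\hat w',\psi/g$ are bounded, and*
$$Z_\pm=(1+a_\pm)E_\pm+O(|\lambda|^{-1}).$$
*Moreover, $(1+a_+)E_+<(1+a_-)E_-$.*

*Proof.* We have
$$\Psi(\tau)=-\int_1^\tau \exp\Big(\lambda\int_y^\tau \frac{2a}g\Big)(E^2hW)(y)\,dy .$$
The exponential has modulus at most $1$ on both sides of $\tau=1$, because $(\tau-1)g<0$. Gronwall's lemma bounds $W$, $W'$ and $\Psi/(\tau-1)$. One integration by parts then gives $|\Psi|\lesssim|\tau-1|/|\lambda|$, which proves the asymptotics.

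Finally,
$$\big(\log(1+a)E\big)'=\frac3{4\tau}\,\frac{1-a}{1+a}-I .$$
This is clearly negative for $\tau\le1$. For $\tau>1$ it is negative because $Q=(u-1)^2-\tau<u^2$ gives $I>3/4$. ∎

**Lemma 4.** *Spectral stability is equivalent to the existence of $c>0$ such that*
$$\Phi_-\neq0\ \text{ on }\operatorname{Re}\lambda\ge0,\qquad |T(i\omega)|^2\le1-\frac{c\,\omega^2}{1+\omega^2}\quad(\omega\in\mathbb R). \tag{6}$$
*The set $\mathcal S_F$ is open. Uniformly on its compact subsets, (6) holds and*
$$|\Phi_-(\lambda)|\gtrsim|1+\lambda|\,e^{\theta_-\operatorname{Re}\lambda},\qquad|T(\lambda)-1|\lesssim\frac{|\lambda|}{|1+\lambda|}\qquad(\operatorname{Re}\lambda\ge0). \tag{7}$$

*Proof.* Condition (S1) says that $\Phi_0\ne0$ and that $|\Phi_+|\ne|\Phi_-|$ on the connected set $\{\operatorname{Re}\lambda\ge0\}\setminus\{0\}$. By Lemma 3, $|T|$ is bounded by a constant less than $1$ for large $|\lambda|$. So $|\Phi_+|<|\Phi_-|$ on the whole set, and (S2) gives (6). The converse is the maximum principle. Openness and uniformity follow from Lemma 3 and the joint continuity of $(1-|T(i\omega)|^2)/\omega^2$ in $(\omega,\tau_+)$. ∎

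## 3. Coordinates and conservation laws

In §§3–5, constants depend only on $F$ and $K$. We consider a solution on $[0,t_1]$ with $\sup_j\operatorname{dist}_j(U(t),\bar U)\le\delta$, where $\delta$ is small.

The Riemann invariants $r=(u-2\tau^{-1/2},\,u+2\tau^{-1/2})$ satisfy
$$r_t+\operatorname{diag}(-a,a)\,r_x=G\mathbf 1,\qquad \mathbf 1=(1,1).$$
Let $\mathsf c(r)=\operatorname{diag}(-a-1,a-1)$, and let $\bar r(z)$ be the smooth profile. Set
$$\bar c=\mathsf c(\bar r),\qquad N(z,v)=G(\bar r+v)\mathbf 1-\mathsf c(\bar r+v)\bar r_z,\qquad B=\partial_vN(z,0).$$
We have $N(z,0)=0$, $\bar r(0)=(F-2,F+2)$ and $\bar r_z(0)=(0,2/m(1))$. For a variation $Y$ of $r$, the variations of $u$ and $\tau$ are $Y^u=(Y_1+Y_2)/2$ and $Y^\tau=(Y_1-Y_2)/(2a)$.

Put $b_0=(F+2)m(1)/2$ and $e=\bar r-(4z+b_0)\bar r_z$, so that $e(0)=(3d,0)$. Differentiating the exact solutions $k\bar r\big((x-x_0-k^3t)/k^4\big)$ in $x_0$ and $k$ gives
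$$(\bar c\,\partial_z-B)\bar r_z=0,\qquad(\bar c\,\partial_z-B)e=3\bar r_z. \tag{8}$$
The first identity, at $z=0$, shows that $B_{22}(0)=0$.

### 3.1 Cells

Since $g'(1)\ne0$, cell $j$ contains exactly one point $x_j(t)$ where $G=0$. At that point $r=k_j(t)\bar r(0)$ for some $k_j$ close to $1$. Both $x_j$ and $k_j$ are $C^1$. Write
$$r=k_j(\bar r+v_j)(t,z),\qquad z=\frac{x-x_j}{k_j^4},\qquad k_j=1+\sigma_j,\qquad\dot x_j=k_j^3(1+b_j).$$
Then $v_j(t,0)=0$. Dropping the index,
$$kv_t+\big(\mathsf c(\bar r+v)-b-4z\dot k\big)v_z=N(z,v)+b\bar r_z-\dot k(\bar r+v-4z\bar r_z).$$
At $z=0$ this reads
$$(2+b)\,\partial_zv_1=(F-2)\dot k,\qquad b\,\big(2/m(1)+\partial_zv_2\big)=(F+2)\dot k .$$
Hence $\dot k=O(\|v\|_{C^1})$ and $b=b_0\dot k+O(\|v\|_{C^1}^2)$.

Shock $j$ has coordinate $z=\alpha_j<0$ in cell $j$, and $z=\beta_j>0$ in cell $j-1$. Let $\bar\alpha_j,\bar\beta_j$ be the values for $\bar U$. We pull $v_j$ back to a function $V_j$ on the fixed interval $(\bar\alpha_j,\bar\beta_{j+1})$ by the map
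$$z\mapsto z+(\alpha_j-\bar\alpha_j)\chi_1(z)+(\beta_{j+1}-\bar\beta_{j+1})\chi_2(z).$$
Here $\chi_1,\chi_2$ are fixed cutoffs, supported in $z<0$ and $z>0$ respectively, and equal to $1$ near the respective endpoints. We obtain
$$V_t+\mathsf CV_z-BV+\dot\sigma e=f^0,\qquad\|\mathsf C-\bar c\|_{H^2}\lesssim\delta,\qquad\|f^0\|_{H^2}\lesssim\delta\|V\|_{H^2}, \tag{9}$$
with $\mathsf C$ diagonal.

### 3.2 Shocks

At shock $j$, the sign $+$ refers to cell $j$ and $z_+=\bar\alpha_j$. The sign $-$ refers to cell $j-1$ and $z_-=\bar\beta_j$. The quantities $\ell,\kappa,\Phi_\pm,T$ are those of $\tau_+=\tau_j$. Define
$$D_j=\|V_j\|_{H^2}+\|V_{j-1}\|_{H^2}+|\sigma_j-\sigma_{j-1}| .$$

The linearized Hugoniot relation is $[H(\delta r)]=0$, where
$$H(Y)=2Y^u+(1+a^2)Y^\tau=\frac{(1+a)^2Y_1-(1-a)^2Y_2}{2a},\qquad H(\bar r_z)=-g. \tag{10}$$
Since $g_-\ne0$, the nonlinear Hugoniot relation determines $\beta_j$ smoothly from $k_j$, $\alpha_j$, $[k]$ and the traces of $V$. In particular $\beta_j=\beta^0(\alpha_j)+O(D_j)$, where $\beta^0$ is given by the steady relation (2) and has derivative $g_+/g_-$. Also $\dot\xi_j=k_j^3+O(D_j)$. Consequently
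$$|\dot\sigma_j|+|\dot\sigma_{j-1}|+|\dot\alpha_j|+|\dot\beta_j|\lesssim D_j,\qquad \operatorname{dist}(U,\bar U)^2\simeq\sum_j\big(\sigma_j^2+(\alpha_j-\bar\alpha_j)^2+D_j^2\big). \tag{11}$$

Introduce the functionals
$$\mathcal L_\pm Y=H(Y(z_\pm))+\kappa\int_0^{z_\pm}Y^\tau\,dz$$
and the sizes
$$\varepsilon_j=|\sigma_j(0)|+D_j(0),\qquad S_j=\varepsilon_j+\|D_j\|_{L^2(0,t_1)}+D_j(t_1)+|\sigma_j(t_1)| .$$

**Lemma 5.**

*(a) There is a smooth function $R^0(k,\alpha)$ with $R^0(1,\alpha)=\alpha$, and a function $R_j=R^0(k_j,\alpha_j)+O(D_j)$, such that $\dot R_j=O(D_j^2)$.*

*(b) There are functions $q_j,q_j^1=O(\delta D_j)$ such that*
$$3\ell(\tau_*)[\sigma]+\partial_t[\mathcal L(V+\sigma e)]=q_j+\partial_tq_j^1, \tag{12}$$
$$\Big|\int_0^{t_1}\sigma_jq_j\,dt\Big|\lesssim\delta S_j^2. \tag{13}$$

*Proof.* Write $k,\sigma,\alpha,D$ for $k_j,\sigma_j,\alpha_j,D_j$ outside jump brackets. Consider the corrected mass and length between consecutive points $x_j$:
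$$M=x_j-x_{j-1}-\tfrac{b_0}4[k^4],\qquad X=\int_{x_{j-1}}^{x_j}\tau\,dx-\tfrac{b_0}2[k^2].$$
At $x_j$ we have $u+\tau\dot x_j=k_j(F+1+b_j)$. Using $\tau_t=u_x$, $F+1=3\tau_*$ and $b=b_0\dot k+O(D^2)$, we get
$$\dot M=3k^2[k]+O(D^2),\qquad\dot X=3\tau_*[k]+O(D^2). \tag{14}$$
Moreover,
$$M=k^4M^0(\alpha)+M^1,\qquad X=k^2X^0(\alpha)+X^1,$$
where $M^0=\beta^0(\alpha)-\alpha$, $X^0=\int_\alpha^{\beta^0(\alpha)}\bar\tau\,dz$, and $M^1,X^1=O(D)$.

(a) The one-form $\tau_*\,d(k^4M^0)-k^2\,d(k^2X^0)$ has $d\alpha$-coefficient $\ell(\tau_*)[\tau]/g_-\ne0$ at $(1,\bar\alpha_j)$. So near this point it has an integrating factor $\mu$ and a first integral $R^0$, normalized by $R^0(1,\alpha)=\alpha$. Put
$$R^1=\mu(\tau_*M^1-k^2X^1),\qquad R_j=R^0+R^1 .$$
By (11) and (14), $\dot R_j=\mu(\tau_*\dot M-k^2\dot X)+O(D^2)=O(D^2)$.

(b) We have $\kappa X+\ell(0)M=-[J]$, where on either side
$$J_\pm=\int_{x_\pm}^{\xi_j}\ell(\tau)\,dx+b_0\Big(\frac{\kappa k_\pm^2}2+\frac{\ell(0)k_\pm^4}4\Big),\qquad x_+=x_j,\quad x_-=x_{j-1}.$$
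Let $\tilde z_\pm$ be the variations of $\alpha_j,\beta_j$. Using $e^\tau=-2\bar\tau-(4z+b_0)\bar\tau_z$, the first variation of $J_\pm$ at $\bar U$ is
$$g_\pm\big(\tilde z_\pm+(4z_\pm+b_0)\sigma_\pm\big)+\kappa\int_0^{z_\pm}(V+\sigma e)^\tau dz .$$
The variation of the trace of $r$ is $V+\sigma e+(\tilde z+(4z+b_0)\sigma)\bar r_z$. Thus (10) gives
$$\big[g\big(\tilde z+(4z+b_0)\sigma\big)\big]=[H(V+\sigma e)].$$

It follows that
$$\mathcal J=\kappa X+\ell(0)M+[\mathcal L(V+\sigma e)]$$
has zero differential at $\bar U$, as a smooth function of $(k,\alpha,[k],V_j,V_{j-1})\in\mathbb R^3\times C^0\times C^0$. Hence $\mathcal J=\varphi(k,\alpha)+O(\delta D)$ with $d\varphi(1,\bar\alpha_j)=0$. By (14), the left side of (12) equals
$$\dot{\mathcal J}-\frac{\ell(0)}{\tau_*}(k^2-1)\dot X+O(D^2).$$
Also $(k^2-1)\dot X^1=\partial_t\big((k^2-1)X^1\big)+O(D^2)$. Using $(\sigma,R^0)$ as coordinates in place of $(k,\alpha)$, we obtain (12) with
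$$q_j=h_1\dot\sigma+h_2\dot R^0+O(D^2),$$
where $h_1,h_2$ are smooth functions of $(\sigma,R^0)$ vanishing at $(0,\bar\alpha_j)$.

To prove (13), let
$$h_0=\int_0^\sigma s\,h_1(s,R^0)\,ds,\qquad h_3=\sigma h_2-\partial_{R^0}h_0 .$$
Then $h_0=O(\delta\sigma^2)$, $h_3=O(\delta|\sigma|)$ and $\dot h_3=O(\delta D)$. By (a), $\dot R^0=-\dot R^1+O(D^2)$. Therefore
$$\sigma q_j=\dot h_0+h_3\dot R^0+O(\delta D^2)=\partial_t(h_0-h_3R^1)+O(\delta D^2).$$
Integration gives (13). ∎

## 4. Nonlinear damping

The next estimate uses weights and a compensator, as does the linear estimate of [RZ]. It requires no spectral assumption.

**Lemma 6.** *Let $\mathcal E_0=\sum_j(\|V_j\|_{L^2}^2+|\sigma_j-\sigma_{j-1}|^2)$. There is an energy $\mathcal E\simeq\sum_jD_j^2$, finite on $[0,t_1]$, such that*
$$\dot{\mathcal E}+c\,\mathcal E\le C\mathcal E_0 .$$
*In particular, $\dot{\mathcal E}\le C\mathcal E$.*

*Proof.* In one cell, for components $\{i,i'\}=\{1,2\}$, set
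$$P_i=\partial_z^2V_i-\frac{B_{ii'}}{\bar c_i-\bar c_{i'}}\,\partial_zV_{i'} .$$
Differentiate (9) twice and use $|\dot\sigma|\lesssim\|V\|_{C^1}$. The second term of $P_i$ cancels the off-diagonal coupling, leaving
$$(\partial_t+\mathsf C_i\partial_z)P_i=(B_{ii}-2\partial_z\bar c_i)P_i+O_{L^2}\big(\delta\|V\|_{H^2}+\|V\|_{C^1}\big).$$
For a weight $\omega_i>0$, therefore,
$$\frac d{dt}\int\omega_iP_i^2+\omega_i\mathsf C_iP_i^2\Big|_{\rm left}^{\rm right}=\int\Gamma_iP_i^2+O\big(\delta\|V\|_{H^2}^2+\|V\|_{C^1}\|V\|_{H^2}\big),$$
where $\Gamma_i=\partial_z(\omega_i\bar c_i)+2\omega_i(B_{ii}-2\partial_z\bar c_i)$. With $a$ evaluated on the profile, choose
$$\omega_1=(1+a)^7a^{-2}e^{-\eta z},\qquad\omega_2=L_1e^{-L_2z^2}.$$

*Interior terms.* We have
$$\Gamma_2/\omega_2=-2L_2z(a-1)-3a_z+2B_{22}.$$
Here $a_z>0$, $B_{22}(0)=0$, and $z(a-1)>0$ for $z\ne0$. So $\Gamma_2<0$ when $L_2$ is large.

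For the first family, $B_{11}=-\tau u-\dfrac{u^2+(1-a)a_z}{2a}$. Hence
$$\frac{\Gamma_1}{\omega_1}=\eta(1+a)-2\tau u-\frac{u^2-(1-a)a_z}a .$$
Since $a_z=\dfrac{3a\tau^2Q}{2(\tau^2+\tau+1)}$, we have $(1-a)a_z\le\frac38Q<u^2$. So $\Gamma_1<0$ when $\eta>0$ is small.

*Boundary terms.* Let $\Lambda=\operatorname{diag}(-a,a)$. The second derivative of $r$ along a shock is $(\Lambda-\dot\xi_j)^2r_{xx}$ plus a smooth function of the traces of $r$ and $r_x$. Differentiate the Hugoniot relation twice, and subtract the same identity for the steady shock with parameters $(k_j,\alpha_j)$. By (10),
$$\Big[\frac{(1+a)^4P_1-(1-a)^4P_2}a\Big]=O\big(\delta|P_+|+\delta|P_-|+\|V_j\|_{C^1}+\|V_{j-1}\|_{C^1}+|[\sigma]|\big).$$

Put $A_\pm=((1+a)^4P_1/a)_\pm$. Up to factors $1+O(\delta)$, the first family contributes
$$e^{-\eta z_-}A_-^2-e^{-\eta z_+}A_+^2$$
to the energy derivative at this shock, and $z_+<0<z_-$. The second family is outgoing on both sides, and contributes at most $-cL_1(P_{2,+}^2+P_{2,-}^2)$. Take $L_1$ large and then $\delta$ small. By Young's inequality, the total contribution is at most
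$$C\big(\|V_j\|_{C^1}^2+\|V_{j-1}\|_{C^1}^2+[\sigma]^2\big).$$

*Summation.* Let $\mathcal E=\mathcal E_0+\sum_{\text{cells}}\sum_i\int\omega_iP_i^2$. We have $|\dot{\mathcal E}_0|\lesssim(\mathcal E_0\sum D_j^2)^{1/2}$, and $\|V\|_{C^1}\le\epsilon\|V\|_{H^2}+C_\epsilon\|V\|_{L^2}$ for every $\epsilon>0$. These give the norm equivalence and the stated inequality.

To justify the infinite sums, first insert the factor $e^{-\eta'|j|}$. For small $\eta'$ this preserves the strict boundary inequality. Apply Gronwall's lemma and let $\eta'\to0$. ∎

By (11), $(\sigma_j(t))_j$ is also bounded in $\ell^2$ on $[0,t_1]$.

## 5. Proof of Theorem 1

### 5.1 The cell problem

Let $\Theta=\max_K\theta_-$.

**Lemma 7.** *Let $\operatorname{Re}\lambda\ge0$, and let $f\in H^1$ satisfy $f_2(0)=0$. The problem*
$$(\lambda+\bar c\,\partial_z-B)V=f,\qquad V(0)=0$$
*has a unique continuous solution $\mathcal K_\lambda f$. It is analytic in $\lambda$ for $\operatorname{Re}\lambda>0$, and*
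$$|\mathcal K_\lambda f(z)|\lesssim e^{\max(\theta(\bar\tau(z)),0)\operatorname{Re}\lambda}\|f\|_{H^1}.$$
*The function $Y_\lambda=e-\lambda\mathcal K_\lambda e$ satisfies*
$$3\ell(\tau_*)+\lambda\mathcal L_\pm Y_\lambda=3d\,\Phi_\pm(\lambda),\qquad|Y_\lambda-e|\lesssim e^{\Theta\operatorname{Re}\lambda}\frac{|\lambda|}{|1+\lambda|}. \tag{15}$$

*Proof.* The problem is equivalent to
$$V_i(z)=\int_0^z\exp\Big(-\lambda\int_y^z\frac1{\bar c_i}\Big)\frac{(BV+f)_i}{\bar c_i}(y)\,dy .$$
The exponential has modulus at most $1$, except when $i=1$ and $z>0$. In that case it equals $e^{\lambda(\theta(\bar\tau(z))-\theta(\bar\tau(y)))}$.

Let $\Sigma(z)$ be the supremum between $0$ and $z$ of $|V|$ divided by the stated exponential weight. In this weighted sense, the first equation gives $|V_1(z)|\lesssim|z|(\Sigma(z)+\|f\|_{H^1})$. Also $B_{22}/\bar c_2$ is bounded and $|f_2(y)|\le|y|^{1/2}\|f\|_{H^1}$. The second equation therefore gives
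$$\Sigma(z)\lesssim\|f\|_{H^1}+\Big|\int_0^z\Sigma\Big| .$$
Volterra iteration gives existence, uniqueness, analyticity and the bound.

For $\lambda\ne0$, define $Y$ by
$$Y^\tau=3\bar\tau_z(d\,w'+1)/\lambda,\qquad Y^\tau+Y^u=3d\,w .$$
This is a normal mode plus $3\bar r_z/\lambda$. By (8), $(\lambda+\bar c\partial_z-B)(Y-e)=-\lambda e$. The initial conditions for $w$ give $Y(0)=e(0)$. Hence $Y=Y_\lambda$. At $\tau_\pm$,
$$\lambda\mathcal LY=6d\lambda w-3g(d\,w'+1)+3\kappa(d\,w+\tau-\tau_*)=3d\,\Phi-3\ell(\tau_*).$$
The bound in (15) follows from the bound on $\mathcal K_\lambda$ when $|\lambda|\le1$. When $|\lambda|\ge1$ it follows from the explicit formula and Lemma 3. ∎

### 5.2 Transmission of the signal

Let $\|\cdot\|$ denote the norm of $L^2(0,t_1)$, and put $\varrho_j=\varepsilon_j+\delta S_j$. We use the Paley–Wiener theorem in the following form: a bounded analytic multiplier on $\operatorname{Re}\lambda>0$, with values in operators between Hilbert spaces, acts causally and boundedly on $L^2(0,\infty)$. It therefore acts on $L^2(0,t_1)$ with the same bound.

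Remove the initial data by setting
$$\tilde\sigma_j=\sigma_j-e^{-t}\sigma_j(0),\qquad\tilde V_j=V_j-e^{-t}V_j(0),\qquad\tilde q^1=q_j^1-e^{-t}q_j^1(0).$$
By (9), in the two cells adjacent to shock $j$,
$$(\partial_t+\bar c\,\partial_z-B)\tilde V+e\,\partial_t\tilde\sigma=f,\qquad\|f\|_{L^2(0,t_1;H^1)}\lesssim\varrho_j .$$
Evaluating at $z=0$ shows that $f_2(t,0)=0$. Equation (12) holds for the new variables, with $\tilde q=q_j+O(\varepsilon_j)e^{-t}$.

Extend $\tilde V,\tilde\sigma,\tilde q^1$ beyond $t_1$ by reflection and cutoff, and define $f,\tilde q$ there by the equations. By causality, the extension will not affect any estimate. Taking Laplace transforms without changing notation, Lemma 7 gives
$$\tilde V=(Y_\lambda-e)\tilde\sigma+\mathcal K_\lambda f. \tag{16}$$
Substituting in (12) and using (15),
$$n:=\tilde\sigma_{j-1}-T\tilde\sigma_j=-\frac{\tilde q+\lambda\big(\tilde q^1-[\mathcal L\mathcal K_\lambda f]\big)}{3d\,\Phi_-(\lambda)} .$$

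By (7) and Lemma 7, the multipliers
$$\frac{1+\lambda}{\Phi_-},\qquad\frac{1+\lambda}{\Phi_-}\,\mathcal L_\pm\mathcal K_\lambda,\qquad\frac{1+\lambda}\lambda\Big(\frac1{\Phi_-}-\frac1{\Phi_0}\Big)$$
are bounded and analytic. Consequently
$$n=-\frac{\tilde q}{3d\,\Phi_0}+\partial_tn^1,\qquad n^1(0)=0,\qquad\|n\|+\|n^1\|_{H^1(0,t_1)}+|n^1(t_1)|\lesssim\varrho_j. \tag{17}$$

By (11) and (7),
$$\|\partial_t\tilde\sigma_j\|+\|(T-1)\tilde\sigma_j\|+\int_0^{t_1}e^{-t}|\tilde\sigma_j|\,dt\lesssim S_j .$$
So (13) gives $|\int_0^{t_1}\tilde\sigma_j\tilde q|\lesssim\varrho_jS_j$. Integration by parts and (17) give $|\int_0^{t_1}\tilde\sigma_j\partial_tn^1|\lesssim\varrho_jS_j$. Expanding the square of $T\tilde\sigma_j+n$, we conclude that
$$\|\tilde\sigma_{j-1}\|^2\le\|T\tilde\sigma_j\|^2+C\varrho_jS_j. \tag{18}$$

### 5.3 Telescoping

Let $y_j$ solve $\dot y_j+y_j=\tilde\sigma_j\mathbf 1_{(0,t_1)}$ with $y_j(0)=0$. Apply Plancherel's theorem and (6) to $\tilde\sigma_j\mathbf 1_{(0,t_1)}$. Since $\int_{t_1}^\infty\dot y_j^2=y_j(t_1)^2/2$, we get
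$$\|T\tilde\sigma_j\|^2+c\big(\|\dot y_j\|^2+\tfrac12y_j(t_1)^2\big)\le\|\tilde\sigma_j\|^2 .$$
Combine this with (18) and sum over $j$. The finite sums $\sum\|\tilde\sigma_j\|^2$ cancel. With $S^2=\sum S_j^2<\infty$,
$$\sum_j\big(\|\dot y_j\|^2+y_j(t_1)^2\big)\lesssim(\varepsilon+\delta S)S. \tag{19}$$

Suppose first that $t_1\ge\Theta$. By (7) and (17),
$$\|\tilde\sigma_j-\tilde\sigma_{j-1}\|\lesssim\|\dot y_j\|+\varrho_j .$$
Multiply (16) by the delay $e^{-\lambda\Theta}$. Lemma 7 then gives
$$\|\tilde V_j\|_{L^2(0,t_1-\Theta;L^2)}\lesssim\|\dot y_j\|+\varrho_j .$$
Hence $\int_0^{t_1-\Theta}\mathcal E_0\lesssim\varepsilon^2+(\varepsilon+\delta S)S$. Apply Lemma 6 on $[0,t_1-\Theta]$, and use $\dot{\mathcal E}\le C\mathcal E$ on the remaining interval of fixed length. This yields
$$\mathcal E(t_1)+\int_0^{t_1}\mathcal E\lesssim\varepsilon^2+(\varepsilon+\delta S)S. \tag{20}$$
If $t_1<\Theta$, then (20) follows directly from $\dot{\mathcal E}\le C\mathcal E$.

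Finally, on $[0,t_1]$ we have $\tilde\sigma_j-y_j=e^{-t}*\partial_t\tilde\sigma_j$. Thus $|\sigma_j(t_1)|\lesssim|y_j(t_1)|+\varepsilon_j+\|D_j\|$. Together with (19) and (20), this gives $S^2\lesssim\varepsilon^2+\varepsilon S+\delta S^2$. For $\delta$ small and fixed,
$$S\lesssim\varepsilon\quad\text{uniformly in }t_1. \tag{21}$$

### 5.4 Global existence and convergence

Lemma 5(a) and (21) give $\sum_j\int_0^{t_1}|\dot R_j|\lesssim\varepsilon^2$. Since $\alpha_j=R_j+O(|\sigma_j|+D_j)$, (11) yields $\operatorname{dist}(U(t_1),\bar U)\le C\varepsilon$.

If $\varepsilon_0$ is small, the local theory extends the solution by the fixed time $t_0$ while preserving the bound $\delta$. By induction the solution is global and the estimate holds for all time.

Now $\int_0^\infty\mathcal E<\infty$ and $\dot{\mathcal E}\le C\mathcal E$, so $\mathcal E(t)\to0$. Hence
$$\sup_j\sigma_j^2\le2\|(\sigma_j)\|_{\ell^2}\|(\sigma_j-\sigma_{j-1})\|_{\ell^2}\to0 .$$
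The sequence $(R_j(t)-R_j(0))_j$ converges in $\ell^1$. So $\alpha_j\to R_j(\infty)$, $\beta_j\to\beta^0(R_j(\infty))$ and $\dot\xi_j\to1$, uniformly in $j$. Take $\tau_j^\infty=\bar\tau(R_j(\infty))$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Now $0<d\le1/3$. We shall show that, for the wave with $\Phi_0=0$,
$$|Z_+(\lambda)|<3.1,\qquad\operatorname{Re}Z_-(\lambda)>3.2\qquad(\operatorname{Re}\lambda\ge0). \tag{22}$$
In this section $x$ and $y$ denote the scaled variables $\tau=1+d\,x$ and $y=-x$. Write $\tau_+=1+d\,x_+$ and $\tau_-=1-d\,y_-$. Then
$$Q=d\,\mathcal Q,\qquad\mathcal Q=3(2-x)+d(3-x)^2,\qquad g=-d^2x\mathcal Q,\qquad u=2+d(3-x).$$

### 6.1 The critical wave

Let $n=\tau_+\tau_-$. By (2), $(\tau_+-1)(1-\tau_-)=(2n+1)(n-1)$. So $n>1$ and
$$\frac1{y_-}=\frac1{x_+}+c_0d,\qquad c_0=\frac{2n+2}{2n+1}\in(1,\tfrac43). \tag{23}$$
In particular, $0<x_+-y_-<1$ when $x_+\le1.53$. Factoring the cubic $g-\ell$ gives
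$$\ell(\tau_*)=d^2\big\{(x_+-1)(1+y_-)\big(3+d(5-x_++y_-)\big)-(3+4d)\big\}. \tag{24}$$

For $\tau_+\le\tau_*$ we have $\ell(\tau_*)\le g(\tau_+)<0$. For $\tau_+>\tau_*$, the value $\ell(\tau_*)$ increases strictly with $\tau_+$. Indeed, the intervals $[\tau_-,\tau_+]$ are nested, and $g$ is strictly convex on $(0,2\tau_*)\supset(0,\tau_h)$.

At $x_+=1.38$, (24) is negative, because $0.38\cdot2.38\,(3+5d)<3+4d$. At $x_+=1.43+0.3d$,
$$x_+(x_+-1)-(2-x_+)\big(1+\tfrac43d\,x_+\big)=0.0449-0.2288d+0.434d^2+0.12d^3>0 .$$
By (23) this implies $(x_+-1)(1+y_-)>1$, so (24) is positive. Thus $\tau_c$ exists and is unique.

Until §6.5 we take $\tau_+=\tau_c$. Then
$$1.38<x_+<1.43+0.3d,\qquad\frac1{0.725+4d/3}<y_-<\sqrt2,\qquad0.693<\tau_-,\qquad\tau_+<1.51. \tag{25}$$
Here $y_-<\sqrt2$ follows from $y_-<x_+$ and $(x_+-1)(1+y_-)\le1$. The bound on $\tau_-$ follows from (23), since $2n^2<2.51$ gives $c_0>1.3$.

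Since $\ell(\tau_*)=0$,
$$\frac\ell g=\frac{\mu(x-1)}{x\mathcal Q},\qquad\mu=6+9d-(3+6d)(x_+-y_-)+d\big(x_+y_-+(x_+-y_-)^2\big), \tag{26}$$
where $\mu>0$ is the slope of the chord of $x\mathcal Q$. By (23), $x_+-y_->d\,x_+y_-$. Hence $\mu\le6+9d-2d\,x_+y_-\le6+8d$.

### 6.2 Bounds on the coefficients

In this subsection primes denote $\tau$-derivatives. Write $I=\Pi/Q$, where
$$\Pi=Au(u+2/s)=u\big(1+s+s^{-1}+A(u-2)\big),\qquad A=\frac{s^2+s+1}{2(s+1)} .$$
Put
$$c_1=\frac{2u-1}\Pi,\qquad \nu=\frac{\Pi'}\Pi=\frac{s+2}{2(s+1)(s^2+s+1)}-\frac1u-\frac{1+s^{-3}}{u+2/s},\qquad\epsilon=\frac1{\tau I}.$$
Since $Q'=-(2u-1)$,
$$\frac{I'}I=c_1I+\nu,\qquad p=I\big(1-\tfrac34\epsilon\big),\qquad h=I^2\Big(1-c_1-\big(\tfrac32+\tau \nu\big)\epsilon-\tfrac3{16}\epsilon^2\Big). \tag{27}$$

The ranges in (25) give the following bounds.

| Side | $s$ | $u$ | $c_1$ | $\nu$ |
|---|---|---|---|---|
| $\tau\ge1$ | $[1,\,1.229]$ | $[1.04+0.96\tau,\,3]$ | $[3/7,\,1/2]$ | $-0.94\le\tau \nu\le-0.48$ |
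| $\tau\le1$ | $[0.832,\,1]$ | $[2,\,3.31]$ | $[0.42,\,1/2]$ | $\tau \nu\ge-3/4,\ \ \nu\le-1/3$ |

For $c_1$, use that it decreases in $u\ge2$, together with the second formula for $\Pi$. For $\nu$, estimate its three terms separately, without their signs.

- If $\tau\ge1$, the three terms of $\tau\nu$ lie in $[1/4,\tau/4]$, $[\tau/3,0.61]$ and $[0.4,0.58]$.
- If $\tau\le1$, the three terms of $\nu$ lie in $[1/4,0.307]$, $[0.302,1/2]$ and $[0.376,1/(2\tau)]$.

*Both sides.* By (27),
$$\big(\tfrac23p^2-h\big)/I^2\ge\tfrac{13}{150}-0.44\,\epsilon+\tfrac9{16}\epsilon^2>0 .$$

*The side $\tau\ge1$.* Since $I(1)\ge15/4$, (27) gives $I'/I>2/3$ and $I\ge15/4$ throughout. So $\epsilon\le4/15$, $p>0$, and
$$\big(h-\tfrac13p^2\big)/I^2\ge\tfrac16-0.52\,\epsilon-\tfrac38\epsilon^2>0 .$$

Each of $(\log A)''$, $(\log u)''$ and $(\log(u+2/s))''$ is at least $-1/4$. Since $Q'^2\ge4Q$, we also have $-(\log Q)''\ge(c_1I)^2/2>1$. So $\log I$ is convex, and $I''\ge I'^2/I\ge5/3$. Therefore $p''=I''-3/(2\tau^3)>0$. Using $p'=p^2-h\le\frac23p^2$, we obtain
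$$(E^4h)'=E^4(6pp'-4p^3-p'')<0. \tag{28}$$

*The side $\tau\le1$.* Here
$$\partial_y\log\mathcal Q-\frac1{2+y}=\frac{d(3+y)(1+y)}{(2+y)\mathcal Q}\in[0,d/3]. \tag{29}$$
Since $\nu\le-1/3$, the function $(2+y)I$ increases with $y$. Hence
$$d\cdot I\ge\frac{2+3d/2}{2+y}. \tag{30}$$
With (25), this gives $\tau I>1.77$ and $\tau^2p>0.7$. Also
$$\tau^2h\ge\tfrac12(\tau I)^2-1.27\,\tau I-\tfrac3{16}>-1,$$
so $h\ge-2p$.

**Rescaling.** From now on $x$ is the independent variable. We multiply $p,\psi,\Psi$ by $d$ and $h$ by $d^2$, keeping their names. Then (4) keeps its form, with $\lambda$ multiplied by $d$. The formula for $Z_\pm$ is unchanged, and $p(0)=1$. Integrating $p'=p^2-h\ge p^2/3$, we have proved:
$$p\ge\frac3{3-x},\quad h>0\qquad(0\le x\le x_+), \tag{31}$$
$$0<p\le\frac3{3+y},\quad|h|\le\tfrac23p\qquad(0\le y\le y_-). \tag{32}$$

### 6.3 The upper bound for $Z_+$

A subscript $0$ denotes the solution at $\lambda=0$. Thus $\hat w_0=1-x$ and $\psi_0=p(1-x)-1$. We claim that, for $\operatorname{Re}\lambda\ge0$,
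$$|\psi|\le|\psi_0|\ \text{ on }[0,1],\qquad|\psi|\le E_*/E\ \text{ on }[1,x_+], \tag{33}$$
where $E_*$ is the value of $E$ at $x=1$.

Let $\zeta=\psi/\hat w$. By (4) and $h>0$,
$$|\zeta|'\le|\zeta|^2+2p|\zeta|+h,\qquad\text{that is,}\qquad(|\zeta|+p)'\le(|\zeta|+p)^2 .$$
So $|\zeta|+p\le1/(1-x)$ on $[0,1)$. Since $\hat w'/\hat w=\zeta-p$, it follows that $|\hat w|\ge1-x$. It also follows that $\psi_0\le0$ on $[0,1]$.

Next, let $\omega=E^4h>0$. By (4),
$$|\Psi(x)|^2\le\omega(0)+\int_0^x\omega'|W|^2-\omega(x)|W(x)|^2,$$
with equality at $\lambda=0$. By (28), the right side can only increase when $|W|$ is replaced by its lower bound $\max(W_0,0)$. It then equals $\Psi_0(\min(x,1))^2$. This proves (33).

Since $W'=\psi/E$, formula (5) reads
$$Z_+=(1+a_+)E_++\int_0^{x_+}\Big((1+a_+)\frac{E_+}E-\frac{2a\ell}g\Big)\psi\,dx .$$
Put $\rho=E_*/E_+\ge1$. We estimate three contributions.

1. By (31), $E_*\le8/27$. By (33), $\int_0^1|\psi|/E\le\int_0^1|W_0'|=1$. So the constant term and the first part of the integral over $[0,1]$ contribute at most $4E_+\le32/(27\rho)$.

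2. On $[0,1]$ we have $|\psi_0|\le2x/(3-x)$ and $\mathcal Q\ge(3+4d)(2-x)$. By (26) and $\mu\le6+8d$, the rest of the integral over $[0,1]$ is at most
$$8\int_0^1\frac{1-x}{(2-x)(3-x)}\,dx=8\log\tfrac98<0.943 .$$

3. On $[1,x_+]$, let $L$ be the affine function going from $1/\rho$ to $1$. The function $1/E$ is convex, so $E_+/E\le L$. The function $|g|$ is decreasing there, so $0\le\ell/g\le L$. Also $a\le(1+d)^{-3/2}\le1-d$. The kernel is thus a difference of two numbers in $[0,(2-d)L]$, and $|\psi|\le\rho L$. This interval contributes at most
$$\tfrac13(2-d)(0.43+0.3d)(\rho+1+\rho^{-1})\le0.295\,(\rho+1+\rho^{-1}).$$

Finally, $c_1\ge3/7$ gives $p\le-\frac73(\log\mathcal Q)'$. By (25),
$$\rho\le\Big(\frac{\mathcal Q(1)}{\mathcal Q(x_+)}\Big)^{7/3}\le\Big(\frac{3+4d}{1.71+1.26d}\Big)^{7/3}<5.25 .$$
The sum of the three bounds is convex in $\rho$. It is less than $3.02$ at $\rho=1$ and less than $3.08$ at $\rho=5.25$. Hence $|Z_+|<3.08$.

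### 6.4 The lower bound for $Z_-$

Write (5) as
$$Z_-=(1+a_-)E_-\Big(1+\int_0^{y_-}(1-\phi)\,W_y\,dy\Big),\qquad\phi=\frac{2aE\,\ell/g}{(1+a_-)E_-}.$$

*The prefactor.* We have $(1+a)E=(a^{1/2}+a^{-1/2})\exp\int_\tau^1I\,d\tau$. By (30), (25) and the inequality $\log(1+1/v)\ge1/(v+\frac12)$,
$$\int_{\tau_-}^1I\,d\tau\ge\big(2+\tfrac32d\big)\log\big(1+\tfrac12y_-\big)\ge\frac{2+3d/2}{1.95+8d/3}>0.88 .$$
So $(1+a_-)E_->2e^{0.88}>4.82$.

*The kernel.* At the endpoint, $\phi(y_-)=2a_-/(1+a_-)\in[1,1.27]$. By (26), $\phi$ is a constant multiple of $(1+1/y)\,aE/\mathcal Q$. Moreover,
$$\partial_y\log\frac{aE}{\mathcal Q}=d\Big((1-c_1)I+\frac3{4\tau}\Big)=\frac{3d}{2\tau}+p-\partial_y\log\mathcal Q .$$
The middle expression is at least $1/(2+y)$, by (30). The last is at most $4/3$, by (29) and (32).

Since $(2+y)(1+1/y)=3+y+2/y\ge3+2\sqrt2$, the lower bound gives
$$\phi\le1.27\,\frac{3+y+2/y}{3+2\sqrt2}\le\tfrac29\big(3+y+2/y\big)\le1+\frac4{9y}.$$
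The upper bound gives
$$\phi\ge\exp\Big(-\int_{1/2}^{\sqrt2}\Big(\frac43-\frac1{y(1+y)}\Big)dy\Big)>e^{-0.66}>\frac12 .$$
Thus $|1-\phi|\le\max\big(\frac4{9y},\frac12\big)$.

*The solution.* We have $E_y=pE$ with $0<p\le1$. By (4) and (32),
$$|W_y|\le E^{-2}\int_0^yE^2|h||W|\le\tfrac13(1-e^{-2y})\sup_{[0,y]}|W| .$$
Hence $|W_y|\le\bar W_y$, where $\bar W(y)=\exp\int_0^y\frac13(1-e^{-2v})\,dv$. This function satisfies $1.170<\bar W(8/9)<1.172$ and $\bar W(\sqrt2)<1.371$. Using $1-e^{-2y}\le2y/(1+y)$ on $[0,8/9]$,
$$\int_0^{y_-}|1-\phi||W_y|\,dy\le1.172\cdot\tfrac8{27}\log\tfrac{17}9+\tfrac12(1.371-1.170)<0.33 .$$
So $\operatorname{Re}Z_->0.67\cdot4.82>3.22$. This completes the proof of (22).

### 6.5 Conclusion

By (5) and Lemma 3, $Z_\pm$ depend continuously on $\tau_+$, uniformly in $\operatorname{Re}\lambda\ge0$. So (22) persists for $\tau_+$ slightly larger than $\tau_c$, where $\Phi_0$ is small and positive.

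A zero of $\Phi_-$ in $\operatorname{Re}\lambda\geq0$ would satisfy $\lambda=-\Phi_0/Z_-$. This has negative real part, so there is no such zero.

The functions $Z_\pm$ are bounded on the imaginary axis, analytic near $0$, and real at $0$. Hence $|\operatorname{Im}Z_\pm(i\omega)|\le C|\omega|$, and
$$|\Phi_-(i\omega)|^2-|\Phi_+(i\omega)|^2=\omega^2\big(|Z_-|^2-|Z_+|^2\big)-2\Phi_0\,\omega\operatorname{Im}(Z_--Z_+)\ge(0.6-C\Phi_0)\,\omega^2 .$$
Since $|\Phi_-(i\omega)|^2\lesssim1+\omega^2$, condition (6) holds for small $\Phi_0>0$. By Lemma 4, these waves are spectrally stable.

If $\tau_+<\tau_c$, then $\Phi_-+\Phi_+$ equals $2\Phi_0<0$ at $\lambda=0$. By Lemma 3 it is positive for large real $\lambda$. So there is a positive eigenvalue with $\gamma=-1$. This proves Theorem 2. ∎
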